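\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Neu}{\mathrm{Neu}}
\newcommand{\Dir}{\mathrm{Dir}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Boundary conditions for the critical stochastic heat flow}
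\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the critical two-dimensional stochastic heat flow with boundary conditions. The mollified stochastic heat equation with Neumann boundary condition is shown to converge on every bounded uniform domain, and on every log-Lipschitz domain with a small constant. The critical window is that of the plane, no boundary counterterm is needed, and the limit is a measurable function of the planar flow. Dirichlet and Robin conditions are covered by the same argument.

The smallness assumption cannot be dropped: we exhibit a log-Lipschitz Jordan domain on which the solutions with Neumann boundary condition converge to the \emph{Dirichlet} flow. It follows that $r\log(1/r)$ is the exact borderline modulus of continuity of the boundary for the Neumann condition to survive in the limit.
\end{abstract}

\setcounter{tocdepth}{2}
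\tableofcontents

\section{Introduction}

The stochastic heat equation with multiplicative space-time white noise,
\[
\partial_t u=\tfrac12\Delta u+\xi u ,
\]
is scaling critical in two space dimensions, and so lies outside the scope of both It\^o calculus and the subcritical theories of singular SPDEs. Bertini and Cancrini \cite{BC} found a window of logarithmically small couplings in which the second moments of regularised solutions have a nontrivial limit. The limit of the solutions themselves is the \emph{critical stochastic heat flow}. It was constructed by Caravenna, Sun and Zygouras \cite{CSZ} from directed polymers, and by Tsai \cite{Tsai} from the mollified equation, using the moment formulae of \cite{GQT}. It is now known to attract a large class of linear models \cite{DHP}. These results are set on the whole plane and use translation invariance. Boundary conditions are well understood in one dimension \cite{CS,Par}, while the theory on domains of higher dimension requires a noise that is more regular than white, see for instance \cite{CCL}.

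In this article we ask what becomes of the critical equation in a domain. To our knowledge this was open even for the half-plane. With Dirichlet boundary condition the solution is dominated by the planar one, but with Neumann boundary condition there is no such a priori bound. Two Brownian motions reflected off a flat wall collide twice as often near that wall, and in the bulk a doubling of the coupling makes second moments diverge. In a corner or a spike the enhancement can be arbitrarily large. We show that it is nevertheless harmless up to a sharp threshold of boundary regularity, and that at this threshold it can turn a reflecting boundary into an absorbing one.

\subsection{Main results}\label{sec:results}

Take a smooth probability density $\rho$ on $\R^2$, supported in the ball of radius $1/2$, and set $\rho_\eps=\eps^{-2}\rho(\cdot/\eps)$. Let $\xi_\eps$ be the spatial convolution of $\xi$ with $\rho_\eps$. Its spatial covariance is $R_\eps=\eps^{-2}R(\cdot/\eps)$, where $R=\rho*\rho(-\cdot)$. For a fixed $\theta\in\R$ we consider the It\^o equation
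\begin{equation}\label{e:SHE}
\partial_t u^\eps=\tfrac12\Delta u^\eps+\sqrt{\beta_\eps}\,\xi_\eps u^\eps ,\qquad
\beta_\eps=\frac{2\pi}{|\log\eps|}+\frac{\pi(\theta+c_\rho)}{|\log\eps|^2},
\end{equation}
where $c_\rho=2\gamma_{\mathrm E}-2\log2+2\iint R(x)R(y)\log|x-y|\,dx\,dy$ and $\gamma_{\mathrm E}$ is Euler's constant. We view its fundamental solution on $\R^2$ as a family of random measures $Z^\eps_{s,t}(dx,dy)$. It converges in law to the planar flow $Z$, see Theorem~\ref{thm:Tsai}.

For a bounded domain $D$, let $Z^{\Dir,\eps}$ and $Z^{\Neu,\eps}$ be the fundamental solutions of \eqref{e:SHE} on $D$, driven by the same noise, with homogeneous Dirichlet and Neumann boundary conditions. Their convergence is always understood in law, jointly over finitely many pairs $s<t$, for the weak topology of finite measures on $\bar D\times\bar D$. The Dirichlet problem requires no regularity at all.

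\begin{theorem}\label{thm:Dir}
For every bounded domain $D$, the pair $(Z^\eps,Z^{\Dir,\eps})$ converges as $\eps\to0$ to a limit $(Z,Z^\Dir)$. The measure $Z^\Dir_{s,t}$ is a measurable function, not depending on $\rho$, of the restriction of $Z$ to the time interval $[s,t]$. Its mean is the Dirichlet heat kernel.
\end{theorem}

For the Neumann problem we need two classes of bounded domains. Write $d(x)=\dist(x,\partial D)$. Recall that $D$ is \emph{uniform} if, for some $A$, any $x,y\in D$ are joined in $D$ by a curve of length at most $A|x-y|$ whose points $z$ satisfy $A\,d(z)\ge|z-x|\wedge|z-y|$. Lipschitz domains and the Koch snowflake are examples.

We say that $D$ has \emph{boundary modulus} $\omega$ if each point of $\partial D$ has an open neighbourhood $O$ and a $2$-bi-Lipschitz map $\Phi\colon O\to\R^2$ such that
\[
\Phi(O\cap D)=\Phi(O)\cap\{x_2>\varphi(x_1)\},
\]
where $\varphi\colon\R\to\R$ satisfies $|\varphi(a)-\varphi(a')|\le\omega(|a-a'|)$ for all small enough $|a-a'|$. If $\omega(r)=Kr|\log r|$, we call $D$ \emph{$K$-log-Lipschitz}. Such a domain may have outward cusps, however small $K$ is.

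\begin{theorem}\label{thm:Neu}
There exists $K_0>0$, depending only on $\rho$, with the following property. If $D$ is uniform or $K_0$-log-Lipschitz, then $(Z^\eps,Z^{\Neu,\eps})$ converges as $\eps\to0$ to a limit $(Z,Z^\Neu)$. The measure $Z^\Neu_{s,t}$ is a measurable function, not depending on $\rho$, of the restriction of $Z$ to $[s,t]$. Its mean is the Neumann heat kernel.
\end{theorem}

\begin{remark}
We prove more, namely convergence of the polymer measure on path space tested against any integrable functional. This gives Robin conditions, as well as half-planes and wedges. The limit $Z^\Neu$ is not deterministic and satisfies a Chapman--Kolmogorov equation. See Remarks~\ref{rem:Robin} and~\ref{rem:flow}.
\end{remark}

When the log-Lipschitz constant is large, the boundary condition can change.

\begin{theorem}\label{thm:switch}
There exists a Jordan domain $D$, which is $K$-log-Lipschitz for some $K<\infty$, such that for every $\rho$ and $\theta$ as above the pair $(Z^\eps,Z^{\Neu,\eps})$ converges as $\eps\to0$ to $(Z,Z^\Dir)$.
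\end{theorem}

\begin{corollary}\label{cor:sharp}
Let $\omega$ be a concave modulus of continuity. The conclusion of Theorem~\ref{thm:Neu} holds for all bounded domains whose boundary modulus is a constant multiple of $\omega$ if and only if $\omega(r)=o(r|\log r|)$ as $r\to0$.
\end{corollary}

\begin{remark}
The threshold has a simple heuristic explanation. A path that enters a spike of width $\eps$ and depth $L$ stays there for a time of order $L^2$. Tilting the noise by the weight of this path shifts its average over the spike and over that time span by about $(\beta_\eps L/\eps)^{1/2}$ standard deviations. This is of order one exactly when $L\sim\eps|\log\eps|$. We do not identify the best value of $K_0$.
\end{remark}

\begin{remark}
Changes of boundary condition in singular limits were found by Gerencs\'er and Hairer for subcritical equations. For the KPZ equation the Neumann data can be shifted by a finite amount \cite{GH1}. For $\Phi^4_3$ on a cube, Neumann approximations converge to the Dirichlet solution \cite{GH2}, and this is the closest precedent for Theorem~\ref{thm:switch}. In both cases the cause is a deterministic boundary term, which is present for flat boundaries and can be removed by a counterterm. The mechanism here is different. The mean of $Z^{\Neu,\eps}$ is the Neumann heat kernel for every $\eps$, and the boundary condition changes because uniform integrability fails.
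\end{remark}

\begin{remark}
No explicit moment formulae are available on a general domain, so we do not use a characterisation by moments as in \cite{Tsai}. We assemble the flow on $D$ from pieces of the planar flow, and this only requires a bound on the second moment. The idea of gluing such pieces across short time intervals on which the noise is switched off is due to Clark and Mian \cite{CM}. The proof of Theorem~\ref{thm:switch} uses a change of measure of a kind familiar from directed polymers, see \cite{Lac}.
\end{remark}

Section~\ref{sec:elements} collects what we need about reflected Brownian motion and the planar flow. Section~\ref{sec:Hardy} introduces a two-particle Hardy inequality and verifies it for our two classes of domains. From it we derive a bound on the two-point function in Section~\ref{sec:twopoint}, and then a general convergence theorem in Section~\ref{sec:limit}. The results stated above are proved in Section~\ref{sec:proofs}.

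\section{Reflected paths and the planar flow}\label{sec:elements}

We write $\P$ and $\E$ for probability and expectation with respect to the noise, $\fint$ for averages, and $\kappa$ for a positive constant whose value may change.

\subsection{Main definitions}

Unless stated otherwise, $D$ is a bounded domain with $|\partial D|=0$ such that Lipschitz functions are dense in $H^1(D)$. For uniform domains this holds by \cite{Jones}. For domains with a boundary modulus, density follows by translating and mollifying in each chart.

The form $\frac12\int_D|\nabla f|^2$ on $H^1(D)$ is then a regular Dirichlet form on $\bar D$, and its diffusion $X$ is reflected Brownian motion \cite{FOT}. We write $\mu_x$ for its law started at $x$, set $\mu=\int_D\mu_x\,dx$, and denote its transition density by $P_t(x,y)$. The finite measure $\mu$ is stationary and reversible. Up to the hitting time $\zeta$ of $\partial D$, the process is a planar Brownian motion. The Lyons--Zheng decomposition \cite[Thm~5.7.1]{FOT} expresses the increments of $X$ under $\mu$ through those of a forward and a backward Brownian motion, so that
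\begin{equation}\label{e:osc}
\mu\Big(\sup_{t\le\tau}|X_t-X_0|>\lambda\sqrt\tau\Big)\lesssim e^{-\kappa\lambda^2},\qquad \lambda,\tau>0 .
\end{equation}

For a compact time interval $I$ and continuous paths $X,Y$, set
\begin{align*}
\cE_I(X)&=\exp\Big(\sqrt{\beta_\eps}\int_I\xi_\eps(t,X_t)\,dt-\tfrac12\beta_\eps R_\eps(0)|I|\Big),\\
A_I(X,Y)&=\beta_\eps\int_IR_\eps(X_t-Y_t)\,dt\ \ge0 .
\end{align*}
The weights of non-overlapping intervals are independent, and
\begin{equation}\label{e:moments}
\E\,\cE_I(X)=1,\qquad \E\,\cE_I(X)\cE_I(Y)=e^{A_I(X,Y)} .
\end{equation}
For $F\in L^1(\mu)$ we define
\[
M^\eps_I(F)=\int F(X)\,\cE_I(X)\,\mu(dX),\qquad\text{so that}\qquad \E|M^\eps_I(F)|\le\mu(|F|).
\]
The fundamental solutions on $D$ are given by the Feynman--Kac formula, which we take as their definition: with $I=[s,t]$,
\begin{equation}\label{e:FK}
Z^{\Neu,\eps}_I(f)=M^\eps_I\big(f(X_s,X_t)\big),\qquad
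Z^{\Dir,\eps}_I(f)=M^\eps_I\big(f(X_s,X_t)\one_{X(I)\subset D}\big).
\end{equation}
The second expression only involves killed Brownian motion and makes sense for any bounded domain. The same formula with planar Brownian motion gives $Z^\eps_I$. In particular, $Z^{\Dir,\eps}_I$ is dominated by both $Z^{\Neu,\eps}_I$ and $Z^\eps_I$.

\subsection{Preliminaries}

Our input on the planar flow is the following result of \cite{Tsai}.

\begin{theorem}\label{thm:Tsai}
As $\eps\to0$, $Z^\eps$ converges in law to a limit $Z$ in the space of continuous functions of $(s,t)$ with values in the locally finite measures on $\R^4$, equipped with the vague topology. The law of $Z$ depends only on $\theta$. The measures $Z_I$ of non-overlapping intervals are independent, and $\E Z_I=\E Z^\eps_I$ is the planar heat kernel.
\end{theorem}

\begin{definition}
A family of real random variables $Y^\eps$ \emph{converges along $Z$} to $Y$ if $Y$ is an integrable measurable function of $Z$, the pair $(Z^\eps,Y^\eps)$ converges in law to $(Z,Y)$, and $\E|Y^\eps|\to\E|Y|$.
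\end{definition}

Such a family is uniformly integrable along every sequence $\eps\to0$, so $\E Y^\eps\to\E Y$.

\begin{lemma}\label{lem:along}
\begin{enumerate}
\item[(i)] Finitely many families that converge along $Z$ converge jointly. In particular, their linear combinations converge along $Z$.
\item[(ii)] Suppose that $Y_n^\eps$ converges along $Z$ to $Y_n$ for each $n$, and that
\[
\lim_{n\to\infty}\limsup_{\eps\to0}\E|Y^\eps-Y^\eps_n|=0 .
\]
Then $Y_n$ has a limit in $L^1$, and $Y^\eps$ converges along $Z$ to this limit.
\item[(iii)] If $I_1,\dots,I_m$ are disjoint and $f$ is integrable with respect to $\bigotimes_j\E Z_{I_j}$, then $(\bigotimes_jZ^\eps_{I_j})(f)$ converges along $Z$ to $(\bigotimes_jZ_{I_j})(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) the joint laws are tight, and under any limit point each component is the prescribed function of $Z$. In (ii), part (i) gives $\E|Y_n-Y_m|=\lim_\eps\E|Y^\eps_n-Y^\eps_m|$. Hence $Y_n$ is Cauchy in $L^1$, and the claim follows by the triangle inequality, testing against bounded Lipschitz functions. For continuous and compactly supported $f\ge0$, (iii) follows from the continuous mapping theorem, since the expectations do not depend on $\eps$. The general case follows by density from (i) and (ii).
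\end{proof}

\section{Definition of the Hardy condition and main examples}\label{sec:Hardy}

For $0<\eps\le r_0\le1/4$ and $x,y\in D$, set
\[
r(x)=(d(x)\wedge r_0)\vee\eps,\qquad V(x,y)=\frac{\one_{|x-y|\le r(x)}}{r(x)^2\,|\log r(x)|}.
\]
We will see in Section~\ref{sec:twopoint} that $V$ bounds what is left of the interaction between two paths once its planar part has been removed.

\begin{definition}
Let $b>0$. The domain $D$ satisfies $(\mathrm H_b)$ if for every $r_0$ there exists $C$ such that, for all $\eps\le r_0$ and $f\in H^1(D^2)$,
\begin{equation}\label{e:Hardy}
\int_{D^2}Vf^2\le b\int_{D^2}|\nabla f|^2+C\int_{D^2}f^2 .
\end{equation}
\end{definition}

For any fixed $r_1\le r_0$, the function $V$ is bounded on $\{r(x)\ge r_1\}$, uniformly in $\eps$. In proving \eqref{e:Hardy} we may therefore restrict its left-hand side to $\{r(x)<r_1\}$, with $r_1$ as small as we wish. On this set $d(x)\le r(x)$.

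\subsection{Uniform domains}

\begin{proposition}\label{prop:uniform}
A bounded uniform domain satisfies $(\mathrm H_b)$ for every $b>0$, and $|\{d<r\}|\lesssim r^\gamma$ for some $\gamma\in(0,1]$.
\end{proposition}

\begin{proof}
The boundary of a uniform domain is porous, so its Assouad dimension is less than $2$ \cite[Thm~5.2]{Luu}. Hence there is $\gamma\in(0,1]$ such that $|B\cap\{d<s\}|\lesssim r^2(s/r)^\gamma$ for all discs $B$ of radius $r\ge s$. This gives the second claim.

Let $\Sigma=\{(z,z):z\in\partial D\}\subset\R^4$ and $W=\dist(\cdot,\Sigma)^{-2}$. If $(x,y)$ is within distance $s$ of $\Sigma$, then $d(x)\le s$ and $|x-y|\le2s$. These points therefore occupy a fraction $\lesssim(s/r)^{2+\gamma}$ of any ball $B\subset\R^4$ of radius $r\ge s$. It follows that $(\fint_BW^q)^{1/q}\lesssim r^{-2}$ for $1<q<1+\gamma/2$. The Fefferman--Phong inequality \cite{Fef} states that such a bound for all balls and some $q\in(1,2]$ implies $\int_{\R^4}Wf^2\lesssim\int_{\R^4}|\nabla f|^2$ for $f\in H^1(\R^4)$.

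By \cite{Jones,Rog}, $D$ has an extension operator that is bounded on both $L^2$ and $H^1$. Its tensor square extends $H^1(D^2)$ to $H^1(\R^4)$, so $\int_{D^2}Wf^2\lesssim\|f\|_{H^1(D^2)}^2$. Finally, $V\le9W/|\log r_1|$ on $\{r(x)<r_1\}$, and we take $r_1$ small.
\end{proof}

\subsection{Log-Lipschitz domains}

In the last proof the logarithm in $V$ was only used to make a constant small. We now use all of it. The only tool is the one-dimensional inequality
\begin{equation}\label{e:1d}
\sup_I v^2\le2\fint_Jv^2+2|I|\int_I|v'|^2,
\end{equation}
valid for intervals $J\subset I$ and $v\in H^1(I)$.

\begin{proposition}\label{prop:loglip}
There is an absolute constant $C_1$ such that every $K$-log-Lipschitz domain satisfies $(\mathrm H_b)$ with $b=C_1K$. Furthermore, $|D\cap\{d<r\}|\lesssim r^{1/2}$.
\end{proposition}

\begin{proof}
Cover $\partial D$ by finitely many charts $O_i$. Choose $\chi_i,\tilde\chi_i\in C_c^\infty(O_i)$ with values in $[0,1]$ such that $\sum_i\chi_i^2\le1$, with equality near $\partial D$, and such that $\tilde\chi_i=1$ near the support of $\chi_i$. Set $f_i=\chi_i(x)\tilde\chi_i(y)f$. Then $Vf^2=\sum_iVf_i^2$ where $r(x)$ is small, and $\sum_i|\nabla f_i|^2\le2|\nabla f|^2+Cf^2$. The charts distort distances, areas and gradients by absolute factors. We may thus work on $\Omega=\{x_2>\varphi(x_1)\}$.

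Sorting the points $x$ by the size of $r(x)$, it suffices to prove the following. Let $r$ run over the dyadic numbers below a small $r_1$, and let $E_r\subset\Omega$ be disjoint sets on which $\dist(\cdot,\partial\Omega)\le r$. Then
\begin{equation}\label{e:dyadic}
\sum_rS_r\lesssim K\int_{\Omega^2}|\nabla f|^2+C\int_{\Omega^2}f^2,\qquad
S_r=\frac1{r^2|\log r|}\int_{E_r}\int_{\Omega\cap B(x,r)}f^2\,dy\,dx .
\end{equation}
In the proof of \eqref{e:dyadic}, implicit constants are absolute.

Write $\omega_r=Kr|\log r|$ and $J_r=[2\omega_r,4\omega_r]$. Take $r_1$ so small that, for $r\le16r_1$, the modulus of $\varphi$ at scale $r$ is at most $\omega_r$, and that $r\le\omega_r$ and $\frac32\omega_r\le\omega_{2r}\le2\omega_r$. The intervals $J_r$ then have bounded overlap. We use the volume preserving coordinates
\[
x=(a,\varphi(a)+s),\qquad y=(a',\varphi(a)+s').
\]
Both heights are measured from $\varphi(a)$, so $\partial_sf$, $\partial_{s'}f$ and $\partial_{a'}f$ are components of $\nabla f$. Note that $y\in\Omega$ whenever $|a'-a|\le r$ and $s'>\omega_r$. Define
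\[
N_r=\iint_{|a'-a|\le r}\ \fint_{J_r}\fint_{J_r}f^2\,ds\,ds'\,da'\,da .
\]

We first bound $S_r$ by $N_r$. In the integral defining $S_r$ one has $|a'-a|\le r$, $s\le2\omega_r$ and $s'\le3\omega_r$, and for fixed $x$ and $a'$ the variable $s'$ ranges over a set of length at most $2r$. Hence
\[
S_r\le\frac{2K}{\omega_r}\int_{E_r}\int_{|a'-a|\le r}\sup_{s'}f^2\,da'\,dx ,
\]
where the supremum is over $(\varphi(a')-\varphi(a),4\omega_r]$. We apply \eqref{e:1d} in $s'$ on this interval, and then in $s$ on $(0,4\omega_r]$, both times with $J=J_r$. This gives
\begin{equation}\label{e:SN}
S_r\lesssim K\int_{E_r\times\Omega}|\nabla f|^2+K\int_{\{s'\in J_r\}}|\nabla f|^2+KN_r .
\end{equation}

Next we compare $N_r$ with $N_{\bar r}$, where $\bar r=16r$, by three further applications of \eqref{e:1d}. First move $s$ from $J_r$ to $J_{\bar r}$ along $[2\omega_r,4\omega_{\bar r}]$. Then do the same with $s'$. Finally apply \eqref{e:1d} in $a'$ with $I=J=[a-\bar r,a+\bar r]$, which is allowed because now $s'\ge2\omega_{\bar r}$. Each step costs a factor $2$, and the last one gains a factor $r/\bar r=1/16$. The three gradient terms have prefactors of order $\omega_{\bar r}/\omega_r$, $1$ and $r\bar r/\omega_{\bar r}^2$, all of which are bounded. Therefore
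\[
N_r-\tfrac12N_{16r}\lesssim\int_{\{s'\in J_r\}\cup\{s\in J_{16r}\}}|\nabla f|^2 .
\]
We sum this over $r_2\le r\le r_1$, absorb the terms $\frac12N_{16r}$ with $16r\le r_1$, and let $r_2\to0$. The four remaining terms are bounded by $C\int f^2$. Thus $\sum_rN_r\lesssim\int|\nabla f|^2+C\int f^2$. Together with \eqref{e:SN} and the disjointness of the $E_r$, this proves \eqref{e:dyadic}.

For the last claim, points within distance $r$ of $\partial\Omega$ have $s\le2\omega_r$, so the area in question is $O(r|\log r|)$.
\end{proof}

\section{Estimates on the two-point function}\label{sec:twopoint}

Let $\cL_\eps=\frac12(\Delta_x+\Delta_y)+\beta_\eps R_\eps(x-y)$ on $D^2$, with Neumann boundary condition, and set
\[
f_t(x,y)=(e^{t\cL_\eps}1)(x,y)=\int e^{A_{[0,t]}}\,d(\mu_x\otimes\mu_y).
\]
This is the two-point function of the solution started from $1$. We want to bound it in $L^p$ for large $p$. The potential is critical, so that a direct energy estimate in $L^p$ loses too much, and we first divide by an approximate zero-energy solution.

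\subsection{An approximate ground state}

\begin{lemma}\label{lem:h}
Let $r_0$ be small enough, depending on $\rho$ and $\theta$. For all small enough $\eps$ there is a function $h\ge1$ with $h-1\in C_c^\infty(D^2)$ such that
\begin{enumerate}
\item[(i)] if $h(x,y)\ne1$, then $|x-y|\le r(x)\le d(x)$ and $h(x,y)\lesssim1+\log\big(r(x)/|x-y|\big)$;
\item[(ii)] $|\cL_\eps h|\lesssim Vh$ on $D^2$.
\end{enumerate}
The implicit constants depend only on $\rho$.
\end{lemma}

\begin{proof}
We start with the planar problem. For small $\eps$, the equation
\[
\psi(z)=1-\frac{\beta_\eps}{2\pi}\int\log|z-w|\,R(w)\psi(w)\,dw
\]
is solved by a Neumann series on the closed unit disc, where $\psi=1+O(\beta_\eps)$. The equation then defines $\psi$ on $\R^2$ as a smooth solution of $(\Delta+\beta_\eps R)\psi=0$. Let $m=\int R\psi=1+O(\beta_\eps)$, and let $\nu$ be the probability measure with density $R\psi/m\le2R$. The function $\psi_\eps=\frac{2\pi}{\beta_\eps m}\psi(\cdot/\eps)$ satisfies $(\Delta+\beta_\eps R_\eps)\psi_\eps=0$ and
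\[
\psi_\eps(z)=\alpha_\eps-\int\log|z-\eps w|\,\nu(dw),\qquad\alpha_\eps=\frac{2\pi}{\beta_\eps m}-|\log\eps| .
\]
By the choice of $\beta_\eps$, the constants $\alpha_\eps$ are bounded as $\eps\to0$. For some $c_0$ depending only on $\rho$,
\begin{equation}\label{e:psi}
|\psi_\eps(z)-\alpha_\eps+\log(|z|+\eps)|\le c_0,\qquad|\nabla\psi_\eps(z)|\le\frac{c_0}{|z|+\eps}.
\end{equation}

We cut $\psi_\eps$ off at a scale proportional to $d_*=d\wedge r_0$. Let $\tilde d$ be Stein's regularised distance to $\partial D$ \cite[Ch.~VI]{Stein}, and let $\sigma$ be a small multiple of $\tilde dr_0/(\tilde d+r_0)$. Then $\sigma$ is smooth on $D$ and
\[
d_*\lesssim\sigma\le\tfrac12e^{-c_0-1}d_*,\qquad|\nabla\log\sigma|^2+|\Delta\log\sigma|\lesssim d_*^{-2}.
\]
Put $\ell=\alpha_\eps-\log\sigma$. For small $r_0$ we have $\ell\ge\frac12|\log d_*|\ge1$. Fix a smooth $\Theta\ge0$ with $\Theta(v)=0$ for $v\le-1$ and $\Theta(v)=v$ for $v\ge1$. In the coordinates $\bar x=(x+y)/2$ and $z=x-y$, define
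\[
v=\psi_\eps(z)-\ell(\bar x),\qquad h=1+\Theta(v)/\ell(\bar x).
\]
If $\bar x\notin D$, set $v=-\infty$ and $h=1$.

By \eqref{e:psi}, $v$ differs from $\log(\sigma(\bar x)/(|z|+\eps))$ by at most $c_0$. So $v\ge-1$ implies $|z|+\eps\le d_*(\bar x)/2$. In that case $r(x)=d_*(x)\ge|z|$, and $r(x)$ is comparable to $\sigma(\bar x)$. This proves (i) and shows that $h-1\in C_c^\infty(D^2)$.

Since $\cL_\eps=\frac14\Delta_{\bar x}+\Delta_z+\beta_\eps R_\eps(z)$, we have
\begin{equation}\label{e:Lh}
\cL_\eps h=\beta_\eps R_\eps\Big(h-\Theta'(v)\frac{\psi_\eps}\ell\Big)+\Theta''(v)\frac{|\nabla\psi_\eps|^2}\ell+\tfrac14\Delta_{\bar x}h .
\end{equation}
As $\psi_\eps/\ell=1+v/\ell$, the bracket vanishes for $v\ge1$ and is bounded for $v<1$. If $v<1$ and $|z|\le\eps$, then either $\bar x\notin D$ or $\sigma(\bar x)\lesssim\eps$. In both cases $r(x)$ is comparable to $\eps$, and so $\beta_\eps R_\eps\lesssim V$.

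The second term in \eqref{e:Lh} is supported where $|v|\le1$. There $|z|+\eps$ is comparable to $\sigma$, so this term is of order $\sigma^{-2}\ell^{-1}\lesssim V$. For the third term, the first two derivatives of $\ell\mapsto\Theta(\psi_\eps-\ell)/\ell$ are bounded by a multiple of $h/\ell$ and vanish for $v<-1$. Hence $|\Delta_{\bar x}h|\lesssim h\,\sigma^{-2}\ell^{-1}\one_{v\ge-1}\lesssim Vh$.
\end{proof}

\subsection{Higher integrability}

\begin{proposition}\label{prop:Lp}
For every $p\ge2$ there exists $b(p)>0$, depending only on $p$ and $\rho$, such that the following holds. If $D$ satisfies $(\mathrm H_b)$ with $b=b(p)$, then for every $t_0>0$
\[
\limsup_{\eps\to0}\ \sup_{t\le t_0}\|f_t\|_{L^p(D^2)}<\infty .
\]
\end{proposition}

\begin{proof}
We first insert the weight $h^2$ into \eqref{e:Hardy}. If $h(x,\cdot)$ is not identically $1$, the disc $B=B(x,r(x))$ lies in $D$. Lemma~\ref{lem:h}(i) and the embedding $H^1(B)\subset L^4(B)$ give
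\[
\int_Bh^2g^2\,dy\le\|h\|_{L^4(B)}^2\|g\|_{L^4(B)}^2\lesssim\int_Bg^2\,dy+r(x)^2\int_B|\nabla_yg|^2\,dy .
\]
We divide by $r(x)^2|\log r(x)|$, integrate in $x$, and use $(\mathrm H_b)$, Lemma~\ref{lem:h}(ii) and $h\ge1$. For $g\in H^1(D^2)$ this yields
\begin{equation}\label{e:weighted}
\int|\cL_\eps h|\,hg^2\le C_2\Big(b+\frac1{|\log r_0|}\Big)\int h^2|\nabla g|^2+C\int h^2g^2 ,
\end{equation}
where $C_2$ depends only on $\rho$, and $C$ does not depend on $\eps$.

We can now run the usual $L^q$ estimate for form-bounded potentials (see \cite{LS}), with $q=2p$ and $g=f_t/h$. For fixed $\eps$, this function lies in $H^1(D^2)$ and is bounded above and away from zero. We test the equation for $f_t$ against $hg^{q-1}$ and use the identity
\[
\nabla(hg)\cdot\nabla(hg^{q-1})=h^2\nabla g\cdot\nabla g^{q-1}+\nabla h\cdot\nabla(hg^q).
\]
Since $\nabla h$ has compact support, the last term can be integrated by parts, and we obtain
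\[
\frac1q\frac{d}{dt}\int h^2g^q=-\frac{2(q-1)}{q^2}\int h^2|\nabla g^{q/2}|^2+\int(\cL_\eps h)\,hg^q .
\]
Choose $b=b(p)$ and $r_0$ so that $C_2(b+|\log r_0|^{-1})\le2(q-1)/q^2$, and apply \eqref{e:weighted} to $g^{q/2}$. At time $0$ we have $\int h^2g^q\le|D|^2$. By Gronwall's lemma, $\int h^2g^q$ is then bounded on $[0,t_0]$, uniformly in $\eps$. By Lemma~\ref{lem:h}(i), $\|h\|_{L^q}$ is bounded as well, and $\|f_t\|_{L^p}\le\|h\|_{L^q}\|g\|_{L^q}$.
\end{proof}

\section{Passing to the limit}\label{sec:limit}

We now show that the noise in a thin boundary layer can be switched off at little cost. What remains is, up to a small error, a function of the planar flow.

\begin{theorem}\label{thm:general}
Suppose that $|D\cap\{d<r\}|\lesssim r^\gamma$ for some $\gamma\in(0,1]$, and that $D$ satisfies $(\mathrm H_b)$ with $b=b(p)$ for some $p>2+4/\gamma$. Let $F\in L^1(\mu)$ depend only on the restriction of the path to $I$. Then $M^\eps_I(F)$ converges along $Z$. The limit has mean $\mu(F)$, and it is a function of $(Z_J)_{J\subset I}$ that does not depend on $\rho$.
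\end{theorem}

\begin{proof}
To lighten the notation take $I=[0,1]$. By Lemma~\ref{lem:along}(ii) and density in $L^1(\mu)$, we may assume that $|F|\le1$ and that $F$ depends on the positions of $X$ at finitely many dyadic times.

Let $n$ be large, $\tau=2^{-n}$ and $\delta=n\sqrt\tau$. Partition $[0,1]$ into the intervals $I_j=[j\tau,(j+1)\tau-\tau^2]$, $0\le j<2^n$, and the gaps of length $\tau^2$ that follow them. We call $I_j$ \emph{active} for $X$ if $d(X_{j\tau})>\delta$. Gaps are never active. Let $\cE'(X)$ be the product of the weights $\cE_J(X)$ over the active intervals $J$, and write $\cE=\cE_{[0,1]}$ and $A=A_{[0,1]}$. We first claim that
\begin{equation}\label{e:switchoff}
\lim_{n\to\infty}\limsup_{\eps\to0}\E\Big|\int F\,(\cE-\cE')\,d\mu\Big|=0 .
\end{equation}

Let $\mathcal G$ be the set of paths that, on each interval $J$ of the partition, stay within distance $n|J|^{1/2}$ of their position at the start of $J$. By \eqref{e:osc}, $\mu(\mathcal G^c)\lesssim2^ne^{-\kappa n^2}$. Both $\cE$ and $\cE'$ are positive with mean $1$, so we may replace $F$ by $F\one_{\mathcal G}$ in \eqref{e:switchoff}.

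Expanding the products shows that $\cE-\cE'$ is the sum of $\prod_{J\in S}(\cE_J-1)$ over those sets $S$ of intervals that contain an inactive one. By \eqref{e:moments} and independence,
\[
\E\big[(\cE-\cE')(X)\,(\cE-\cE')(Y)\big]=\sum_S\prod_{J\in S}(e^{A_J}-1),
\]
where now $S$ has to contain an interval inactive for $X$ and an interval inactive for $Y$. All terms are nonnegative, and the sum over all $S$ containing a given $J$ equals $(1-e^{-A_J})e^A$. Hence
\begin{equation}\label{e:cov}
0\le\E\big[(\cE-\cE')(X)\,(\cE-\cE')(Y)\big]\le\sum_{J\text{ inactive for }X}\one_{A_J>0}\,e^{A}.
\end{equation}

Suppose that $\eps\le\tau$ and $X,Y\in\mathcal G$, and that $J$, with left endpoint $t$, contributes to \eqref{e:cov}. The two paths come within distance $\eps$ during $J$, so $|X_t-Y_t|\le3n|J|^{1/2}$. If $J$ is not a gap, then also $d(X_t)\le\delta$. In either case $(X_t,Y_t)$ lies in a deterministic set $B_J\subset \bar D^2$ with $|B_J|\lesssim n^3\tau^{1+\gamma/2}$. By the Markov property, reversibility and Proposition~\ref{prop:Lp}, for small $\eps$,
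\[
\int\one_{B_J}(X_t,Y_t)\,e^A\,d(\mu\otimes\mu)=\int_{B_J}f_tf_{1-t}\lesssim|B_J|^{1-2/p}.
\]
Summing over the $2/\tau$ intervals, we find
\[
\limsup_{\eps\to0}\E\Big|\int_{\mathcal G}F\,(\cE-\cE')\,d\mu\Big|^2\lesssim n^3\,\tau^{(1+\gamma/2)(1-2/p)-1}.
\]
The exponent is positive because $p>2+4/\gamma$, which proves \eqref{e:switchoff}.

For large $n$, $F$ is a function of the points $x_j=X_{j\tau}$. By the Markov property,
\begin{equation}\label{e:product}
\int F\cE'\,d\mu=\int F(x_0,\dots,x_{2^n})\prod_{j<2^n}\Big(Q_j(dx_j,dy_j)\,P_{\tau^2}(y_j,x_{j+1})\Big)\,dx_{2^n},
\end{equation}
where all variables range over $D$ and
\[
Q_j(dx,dy)=\one_{d(x)\le\delta}\,P_{\tau-\tau^2}(x,y)\,dx\,dy+\one_{d(x)>\delta}\,Z^{\Neu,\eps}_{I_j}(dx,dy).
\]
Let $Y^\eps_n$ be the right-hand side of \eqref{e:product} with each $Z^{\Neu,\eps}_{I_j}$ replaced by $Z^\eps_{I_j}$. As measures,
\begin{equation}\label{e:sandwich}
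|Z^{\Neu,\eps}_{I_j}-Z^\eps_{I_j}|\le(Z^{\Neu,\eps}_{I_j}-Z^{\Dir,\eps}_{I_j})+(Z^\eps_{I_j}-Z^{\Dir,\eps}_{I_j}).
\end{equation}
The mean of the right-hand side is a kernel whose total mass at $x$ is at most $2\mu_x(\zeta\le\tau)$, which is $\lesssim e^{-\kappa n^2}$ for $d(x)>\delta$. We make the replacements one at a time. The factors are independent and their means are sub-Markov kernels, so that, uniformly in $\eps$,
\begin{equation}\label{e:replace}
\E\Big|\int F\cE'\,d\mu-Y^\eps_n\Big|\lesssim2^ne^{-\kappa n^2}.
\end{equation}

Multiplying out the product and integrating out the variables that do not appear in any $Z^\eps_{I_j}$, we see that $Y^\eps_n$ is a constant plus a finite sum of terms as in Lemma~\ref{lem:along}(iii). It therefore converges along $Z$ to the same expression with $Z$ in place of $Z^\eps$. That expression involves neither $\rho$ nor times outside $[0,1]$. The theorem now follows from \eqref{e:switchoff}, \eqref{e:replace} and Lemma~\ref{lem:along}(ii).
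\end{proof}

\section{The stochastic heat equation with boundary conditions}\label{sec:proofs}

\subsection{The Neumann and Dirichlet flows}

\begin{proof}[Proof of Theorem~\ref{thm:Neu}]
Uniform domains satisfy the assumptions of Theorem~\ref{thm:general} by Proposition~\ref{prop:uniform}. By Proposition~\ref{prop:loglip}, so do $K_0$-log-Lipschitz domains, with $\gamma=1/2$, $p=12$ and $K_0=b(12)/C_1$. By \eqref{e:FK}, $Z^{\Neu,\eps}_{s,t}(f)$ converges along $Z$ for every $f\in C(\bar D^2)$. The total mass of $Z^{\Neu,\eps}_{s,t}$ has mean $|D|$, so these random measures are tight. Letting $f$ run over a countable dense set identifies every limit point as the same function of $Z$, with the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Dir}]
Apply Theorem~\ref{thm:general} on a disc containing $\bar D$, with $F=f(X_s,X_t)\one_{X([s,t])\subset D}$, and conclude in the same way.
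\end{proof}

\begin{remark}\label{rem:Robin}
On a Lipschitz domain, a Robin condition with bounded coefficient multiplies $F$ by the exponential of an integral against the boundary local time. This factor is integrable, so Theorem~\ref{thm:general} applies. If $D$ is a half-plane or a wedge with vertex $0$ and $f$ has compact support, we restrict to paths that stay in $B(0,n)$ and apply the theorem on $D\cap B(0,2n)$. The discarded part has a mean that does not depend on $\eps$ and vanishes as $n\to\infty$. Lemma~\ref{lem:along}(ii) then gives Theorem~\ref{thm:Neu} for these domains, in the vague topology.
\end{remark}

\begin{remark}\label{rem:flow}
The measures $Z^\Neu_I$ of non-overlapping intervals inherit their independence from $Z$. The proof of \eqref{e:switchoff}, with a single gap $[s,s+\tau]$ as the only inactive interval, gives the Chapman--Kolmogorov equation in the form used in \cite{CM}: for $r<s<t$ and $f\in C(\bar D^2)$,
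\[
\int f(x,z)\,Z^\Neu_{r,s}(dx,dy)\,P_\tau(y,y')\,Z^\Neu_{s+\tau,t}(dy',dz)\to Z^\Neu_{r,t}(f)\quad\text{in }L^1\text{ as }\tau\to0 .
\]
Finally, let $f=\phi\otimes\phi$ with $0\le\phi\in C_c^\infty(D)$ nonzero. By \eqref{e:sandwich}, $\E|Z^\Neu_{0,\tau}(f)-Z_{0,\tau}(f)|\lesssim e^{-\kappa/\tau}$. The variance of $Z_{0,\tau}(f)$ is $\gtrsim\tau^2$ and its fourth moment is bounded \cite{BC,GQT}, so its fluctuations in $L^1$ are at least polynomial in $\tau$. Hence $Z^\Neu$ is not deterministic.
\end{remark}

\subsection{A domain with spikes at all scales}

Fix $K\ge1$, to be chosen in Lemma~\ref{lem:kill}, and an infinite set $\cN$ of positive integers. Put
\[
w_n=16^{-n},\qquad L_n=Knw_n,\qquad C_n=\{2\pi j2^{-n}:j\text{ odd}\}\subset\R/2\pi\mathbb Z,
\]
and define
\[
\varphi=\sum_{n\in\cN}\varphi_n,\qquad\varphi_n(a)=-Kn\sum_{c\in C_n}(w_n-|a-c|)_+ .
\]
Thus generation $n$ consists of $2^{n-1}$ spikes of width $2w_n$ and depth $L_n$. Removing finitely many elements from $\cN$, we assume that $|\varphi|\le1/10$. Our domain is the Jordan domain
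\[
D=\{re^{ia}:0\le r<e^{-\varphi(a)}\}.
\]
We use the conformal coordinates $(a,x_2)\mapsto e^{ia-x_2}$, in which $D\setminus\{0\}=\{x_2>\varphi(a)\}$. They preserve Dirichlet integrals, distort lengths and areas in $\{|x_2|<1\}$ by absolute factors, and provide $2$-bi-Lipschitz charts near $\partial D$.

\begin{lemma}\label{lem:geometry}
\begin{enumerate}
\item[(i)] If $\omega$ is a concave modulus of continuity with $nw_n\le\omega(w_n)$ for all $n\in\cN$, then $\varphi$ has modulus $3K\omega$. In particular, $D$ is $3K$-log-Lipschitz.
\item[(ii)] For $n\in\cN$, $c\in C_n$ and $|a-c|\le w_n$,
\[
-L_n/6\le\varphi(a)-\varphi(c)\le2Kn|a-c|,\qquad\varphi(c\pm w_n)-\varphi(c)>L_n/2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $m<n$, the sets $C_m$ and $C_n$ are at distance at least $2\pi2^{-n}$. If an arc of length at most $2w_m$ meets the supports of both $\varphi_m$ and $\varphi_n$, then $2\pi2^{-n}\le4w_m$, and so $n>4m$.

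For (i), consider an arc of length $r$. By the above, the generations $n$ with $w_n\ge r$ that meet it grow geometrically with ratio at least $4$. If $m$ is the largest of them, they oscillate on the arc by at most $\frac43Kmr\le\frac43Kr\,\omega(w_m)/w_m\le\frac43K\omega(r)$, by concavity. If $m'$ is the smallest element of $\cN$ with $w_{m'}<r$, the remaining generations contribute at most $\sum_{n\ge m'}L_n\le\frac87L_{m'}\le\frac87K\omega(r)$.

For (ii), the generations $m<n$ that meet the arc $|a-c|\le w_n$ have Lipschitz constants adding up to at most $Kn(\frac14+\frac1{16}+\cdots)=Kn/3$. The generations $m>n$ are nonpositive and vanish at $c$, and on this arc their sum is bounded in absolute value by $\sum_{m>4n}L_m<L_n/6$. Since $\varphi_n(a)-\varphi_n(c)=Kn|a-c|$, the claims follow.
\end{proof}

For $n\in\cN$ and $c\in C_n$, consider the lower half of the spike at $c$,
\[
U_c=\{(a,x_2)\in\bar D:|a-c|<w_n,\ x_2<\varphi(c)+L_n/2\}.
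\]
By Lemma~\ref{lem:geometry}(ii), $U_c$ lies in a rectangle of size $2w_n\times L_n$ and contains the rectangle $|a-c|<w_n/8$, $L_n/4<x_2-\varphi(c)<L_n/2$. Moreover, it communicates with the rest of $\bar D$ only through its top side. The function $v=L_n^{-1}(\varphi(c)+L_n/2-x_2)\one_{U_c}$ therefore belongs to $C(\bar D)\cap H^1(D)$ and satisfies, with absolute constants,
\[
0\le v\le1,\qquad\|v\|_{L^2}^2\gtrsim w_nL_n,\qquad\|\nabla v\|_{L^2}^2\lesssim w_n/L_n .
\]
Apply the spectral theorem and Jensen's inequality to $v$ and the process killed on leaving the relatively open set $U_c$. This gives
\[
\int_{U_c}\mu_x\big(X([0,2T])\subset U_c\big)\,dx\ge\|v\|_{L^2}^2\exp\big(-T\|\nabla v\|_{L^2}^2/\|v\|_{L^2}^2\big).
\]
We now set
\[
T_n=\eta nL_n^2,\qquad q_n=2^{-n/4},
\]
where $\eta>0$ is an absolute constant, so small that for $T=T_n$ the right-hand side above is $\gtrsim2^{-n/8}w_nL_n$. As $|U_c|\lesssim w_nL_n$, for large $n$ there is a compact set $G_c\subset U_c\cap D$ such that
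\begin{equation}\label{e:Gc}
|G_c|\ge q_nw_n^2,\qquad\mu_x\big(X([0,2T_n])\subset U_c\big)\ge q_n\quad\text{for all }x\in G_c .
\end{equation}

\subsection{From Neumann to Dirichlet boundary condition}

Fix $t>0$. Let $\cT_n$ be the set of paths that stay in one of the sets $U_c$, $c\in C_n$, throughout one of the intervals $[jT_n,(j+1)T_n]\subset[0,t]$, $j\in\mathbb Z$. We show that nearly every path that reaches the boundary is trapped in this sense, and that trapped paths typically carry almost no weight. Limits in $n$ are taken along $\cN$.

\begin{lemma}\label{lem:trap}
One has $\mu(\{\zeta\le t\}\setminus\cT_n)\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $K$. Let $G=\bigcup_{c\in C_n}G_c$, and let $O_n(s)$ be the time spent by $X$ in $G$ up to time $s$. Set $N=\lceil q_n^{-2}\rceil$ and $\lambda_n=1/(NT_n)$. We first show that killing at rate $\lambda_n$ on $G$ becomes a Dirichlet condition in the limit, much as in the crushed ice problem of \cite{RT}. The nonnegative function
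\[
u_n(x)=\int\!\!\int_0^\infty e^{-s-\lambda_nO_n(s)}\,ds\,d\mu_x
\]
is the weak solution of $(1-\frac12\Delta+\lambda_n\one_G)u_n=1$ with Neumann boundary condition. Hence
\begin{equation}\label{e:energy}
\int_D\big(\tfrac12|\nabla u_n|^2+u_n^2\big)+\lambda_n\int_Gu_n^2=\int_Du_n\le|D| .
\end{equation}
Let $u$ be a weak limit point of $u_n$ in $H^1(D)$. We claim that $u\in H^1_0(D)$.

For $g\in H^1(D)$, let $\tr g(a)$ be the limit of $g(a,x_2)$ as $x_2\downarrow\varphi(a)$. By \eqref{e:1d}, $\tr$ is bounded from $H^1(D)$ to $L^2(da)$. Write $\omega_r=3Kr|\log r|$. For $c\in C_n$ and small $r$, let
\[
B_c(r)=\{|a-c|<r,\ \varphi(a)<x_2<\varphi(c)+4\omega_r\},
\]
and let $m(r)$ be the average of $u_n$ over the rectangle $B_c(r)\cap\{x_2>\varphi(c)+2\omega_r\}$. The Poincar\'e inequality on this rectangle and \eqref{e:1d} on vertical segments give
\begin{equation}\label{e:Poincare}
\int_{|a-c|<r}\ \sup_{x_2:\,(a,x_2)\in B_c(r)}|u_n-m(r)|^2\,da\lesssim\omega_r\int_{B_c(r)}|\nabla u_n|^2 .
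\end{equation}
We use this for $r_k=2\pi2^{-k}$ with $n\le k\le4n$, where $\omega_{r_k}/r_k\lesssim n$. Note that $G_c\subset B_c(r_{4n})$. With $e_c=\|\nabla u_n\|_{L^2(B_c(r_n))}$, it follows from \eqref{e:Poincare}, the Cauchy--Schwarz inequality and \eqref{e:Gc} that
\begin{gather*}
\Big|\fint_{|a-c|<r_n}\tr u_n-m(r_n)\Big|\lesssim\sqrt n\,e_c,\qquad|m(r_k)-m(r_{k+1})|\lesssim\sqrt n\,e_c,\\
\Big|m(r_{4n})-\fint_{G_c}u_n\Big|\lesssim nq_n^{-1/2}e_c .
\end{gather*}
Adding these bounds, we obtain
\[
\fint_{|a-c|<r_n}\tr u_n\lesssim q_n^{-1/2}\big(w_n^{-1}\|u_n\|_{L^2(G_c)}+n^2e_c\big).
\]
The $2^{n-1}$ arcs $|a-c|<r_n$ are disjoint and cover the circle up to finitely many points. We sum over $c$ and use the Cauchy--Schwarz inequality, \eqref{e:energy}, and $\lambda_n^{-1}\lesssim q_n^{-2}n^3w_n^2$. The result is
\[
\int\tr u_n\,da\lesssim2^{-n/2}q_n^{-1/2}\big(w_n^{-1}\lambda_n^{-1/2}+n^2\big)\lesssim n^22^{-n/8}.
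\]
Since $u\ge0$, it follows that $\tr u=0$.

By the one-dimensional Hardy inequality, $u/(x_2-\varphi(a))$ is then square integrable near $\partial D$. So is $u/(d|\log d|)$, because $x_2-\varphi(a)\lesssim d|\log d|$ there. Consider the cutoffs $\chi_k=1\wedge(k+1-\log|\log d|)_+$, extended by $1$ away from the boundary. They have compact support in $D$ and tend to $1$. Their gradients are bounded by $1/(d|\log d|)$ and supported in shrinking boundary layers. Hence $\chi_ku\to u$ in $H^1(D)$, which proves the claim.

The set $G$ eventually avoids any compact subset of $D$. Therefore $(1-\frac12\Delta)u=1$ in $D$, and the claim identifies $u(x)=\int\!\int_0^\zeta e^{-s}\,ds\,d\mu_x$. In particular $\int u_n\to\int u$ along the whole sequence. For the same reason, if $s<\zeta$ then $O_n(s)=0$ for large $n$, so the part $s<\zeta$ of $\int u_n$ already converges to $\int u$. The part $s\ge\zeta$ must then vanish in the limit. Since $O_n$ is nondecreasing, for every $t'>0$,
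\[
\int(t'-\zeta)_+\,e^{-t'-\lambda_nO_n(t')}\,d\mu\to0,\qquad\text{and so}\qquad\mu\big(\zeta<t',\ O_n(t')\le2NT_n\big)\to0 .
\]

Let $\sigma_1$ be the entrance time of $G$, and $\sigma_{i+1}$ its first entrance time from $\sigma_i+2T_n$ on. If $O_n(t')>2NT_n$, then $\sigma_N\le t'$. By \eqref{e:Gc} and the strong Markov property, the paths with $\sigma_N<\infty$ that stay in a single $U_c$ during none of the intervals $[\sigma_i,\sigma_i+2T_n]$, $i\le N$, have measure at most $|D|(1-q_n)^N$, which tends to $0$. If $t'<t$ and $n$ is large, all other paths with $\sigma_N\le t'$ belong to $\cT_n$. Thus $\mu(\{\zeta<t'\}\setminus\cT_n)\to0$. We conclude by letting $t'\uparrow t$, since $t\mapsto\mu(\zeta>t)$ is continuous by the strong continuity of the Dirichlet heat semigroup.
\end{proof}

\begin{lemma}\label{lem:kill}
If $K$ exceeds an absolute constant, then $M^\eps_{[0,t]}(\one_{\cT_n})\to0$ in probability as $n\to\infty$, uniformly over $\eps\in(w_{n+1},w_n]$.
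\end{lemma}

\begin{proof}
Here all constants are absolute. For these $\eps$ and large $n$ one has $\beta_\eps\ge1/n$. Let $\hat U_c$ be the $w_n$-neighbourhood of $U_c$ in the plane, so that $|\hat U_c|\lesssim w_nL_n$. For $c\in C_n$ and $0\le j\le t/T_n-1$, consider the centred Gaussian variables
\[
S_{c,j}=\xi\big([jT_n,(j+1)T_n]\times\hat U_c\big).
\]
With $m=\sqrt{\beta_\eps}\,T_n$, we have
\[
\frac{m^2}{\E S_{c,j}^2}=\frac{\beta_\eps T_n}{|\hat U_c|}\gtrsim\frac{L_n}{w_n}=Kn .
\]
Let $\mathcal B$ be the event that $S_{c,j}>m/2$ for some $(c,j)$. There are at most $2^nt/T_n\lesssim t\,2^{9n}$ such pairs. Hence $\P(\mathcal B)\lesssim t\,2^{9n}e^{-\kappa Kn}$, which tends to $0$ if $K$ is large.

Now fix $X\in\cT_n$, trapped in $U_c$ during the $j$th interval. By the Cameron--Martin theorem, under the probability measure $\cE_{[0,t]}(X)\,d\P$ the noise is shifted by the function $(s,y)\mapsto\sqrt{\beta_\eps}\,\rho_\eps(X_s-y)\one_{[0,t]}(s)$. During that interval $\rho_\eps(X_s-\cdot)$ is supported in $\hat U_c$, so $S_{c,j}$ has mean $m$ and unchanged variance. It follows that $\E[\cE_{[0,t]}(X)\one_{\mathcal B^c}]\le e^{-\kappa Kn}$. Integrating over $X$ and using Markov's inequality, we get, for every $\delta>0$,
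\[
\P\big(M^\eps_{[0,t]}(\one_{\cT_n})>\delta\big)\le\P(\mathcal B)+\delta^{-1}|D|\,e^{-\kappa Kn}\to0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:switch}]
Take $K$ as in Lemma~\ref{lem:kill}, and let $\cN$ consist of all sufficiently large integers. The domain $D$ is log-Lipschitz by Lemma~\ref{lem:geometry}(i), and depends neither on $\rho$ nor on $\theta$. Given $\eps$, define $n$ by $\eps\in(w_{n+1},w_n]$. By \eqref{e:FK}, the positive measure $Z^{\Neu,\eps}_{0,t}-Z^{\Dir,\eps}_{0,t}$ has total mass
\[
M^\eps_{[0,t]}(\one_{\zeta\le t})\le M^\eps_{[0,t]}(\one_{\cT_n})+M^\eps_{[0,t]}(\one_{\{\zeta\le t\}\setminus\cT_n}).
\]
The first term tends to $0$ in probability by Lemma~\ref{lem:kill}, and the second tends to $0$ in mean by Lemma~\ref{lem:trap}. By stationarity the same holds on every time interval, and the result follows from Theorem~\ref{thm:Dir}.
\end{proof}

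\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
If $\omega(r)=o(r|\log r|)$, the domains in question are $K_0$-log-Lipschitz and Theorem~\ref{thm:Neu} applies. Otherwise, since $\omega$ is nondecreasing, there is a constant $A$ such that $nw_n\le A\omega(w_n)$ for all $n$ in an infinite set $\cN$. By Lemma~\ref{lem:geometry}(i), the domain built from this set has boundary modulus $3KA\omega$. The previous proof shows that $Z^{\Neu,\eps}$ converges to $Z^\Dir$ along $\eps=w_n$, $n\in\cN$. The mean of this limit is the Dirichlet heat kernel, so the conclusion of Theorem~\ref{thm:Neu} fails.
\end{proof}

\begin{thebibliography}{GQT21}
\small

\bibitem[BC98]{BC} L.~Bertini and N.~Cancrini. The two-dimensional stochastic heat equation: renormalizing a multiplicative noise. \emph{J. Phys. A} \textbf{31} (1998), 615--622.

\bibitem[CCL23]{CCL} D.~Candil, L.~Chen and C.~Y.~Lee. Parabolic stochastic PDEs on bounded domains with rough initial conditions: moment and correlation bounds. arXiv:2301.06435.

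\bibitem[CM24]{CM} J.~Clark and B.~Mian. Continuum polymer measures corresponding to the critical 2d stochastic heat flow. arXiv:2409.01510.

\bibitem[CS18]{CS} I.~Corwin and H.~Shen. Open ASEP in the weakly asymmetric regime. \emph{Comm. Pure Appl. Math.} \textbf{71} (2018), 2065--2128.

\bibitem[CSZ23]{CSZ} F.~Caravenna, R.~Sun and N.~Zygouras. The critical 2d stochastic heat flow. \emph{Invent. Math.} \textbf{233} (2023), 325--460.

\bibitem[DHP26]{DHP} H.~Drillick, J.~Hou and S.~Parekh. A universality result for the critical 2d stochastic heat flow. arXiv:2609.15832.

\bibitem[Fef83]{Fef} C.~Fefferman. The uncertainty principle. \emph{Bull. Amer. Math. Soc.} \textbf{9} (1983), 129--206.

\bibitem[FOT11]{FOT} M.~Fukushima, Y.~Oshima and M.~Takeda. \emph{Dirichlet Forms and Symmetric Markov Processes}. Second edition, de Gruyter, 2011.

\bibitem[GH19]{GH1} M.~Gerencs\'er and M.~Hairer. Singular SPDEs in domains with boundaries. \emph{Probab. Theory Related Fields} \textbf{173} (2019), 697--758.

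\bibitem[GH21]{GH2} M.~Gerencs\'er and M.~Hairer. Boundary renormalisation of SPDEs. arXiv:2110.03656.

\bibitem[GQT21]{GQT} Y.~Gu, J.~Quastel and L.-C.~Tsai. Moments of the 2D SHE at criticality. \emph{Probab. Math. Phys.} \textbf{2} (2021), 179--219.

\bibitem[Jon81]{Jones} P.~W.~Jones. Quasiconformal mappings and extendability of functions in Sobolev spaces. \emph{Acta Math.} \textbf{147} (1981), 71--88.

\bibitem[Lac10]{Lac} H.~Lacoin. New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$. \emph{Comm. Math. Phys.} \textbf{294} (2010), 471--503.

\bibitem[LS96]{LS} V.~A.~Liskevich and Yu.~A.~Semenov. Some problems on Markov semigroups. In \emph{Schr\"odinger Operators, Markov Semigroups, Wavelet Analysis, Operator Algebras}, Akademie Verlag, 1996, 163--217.

\bibitem[Luu98]{Luu} J.~Luukkainen. Assouad dimension: antifractal metrization, porous sets, and homogeneous measures. \emph{J. Korean Math. Soc.} \textbf{35} (1998), 23--76.

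\bibitem[Par19]{Par} S.~Parekh. Positive random walks and an identity for half-space SPDEs. arXiv:1901.09449.

\bibitem[Rog06]{Rog} L.~G.~Rogers. Degree-independent Sobolev extension on locally uniform domains. \emph{J. Funct. Anal.} \textbf{235} (2006), 619--665.

\bibitem[RT75]{RT} J.~Rauch and M.~Taylor. Potential and scattering theory on wildly perturbed domains. \emph{J. Funct. Anal.} \textbf{18} (1975), 27--59.

\bibitem[Ste70]{Stein} E.~M.~Stein. \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.

\bibitem[Tsa24]{Tsai} L.-C.~Tsai. Stochastic heat flow by moments. arXiv:2410.14657.

\end{thebibliography}
\end{document}
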